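# Linear matroid parity is in quasi-NC²

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derandomize the isolation lemma for linear matroid parity and linear delta-matroid parity, over every field, using $n^{O(\log n)}$ weight functions that do not depend on the instance. Over the rationals or a fixed finite field, these problems can therefore be solved by uniform circuits of size $n^{O(\log n)}$ and depth $O(\log^2 n)$. We also obtain hitting sets of size $n^{O(\log n)}$ for symbolic matrices with rank-two skew-symmetric coefficients. No quasi-polynomial bound was known for either task. For perfect matching in general graphs, the result improves the $n^{O(\log^2 n)}$ bound of Svensson and Tarnawski. The proof builds on the contraction representations of Koana and Wahlström.

## 1. Introduction

In *linear matroid parity* we are given $n$ pairs of vectors $(a_e,b_e)$ and seek a largest set of pairs whose union is linearly independent. A set of pairs whose union is a basis is a *parity base*. The problem generalizes graph matching and linear matroid intersection.

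Lovász [L79] observed that the parity bases are the monomials of $\operatorname{Pf}\sum_e x_e(a_eb_e^T-b_ea_e^T)$. We consider the more general multilinear polynomials

$$P=\operatorname{Pf}\Big(A_0+\sum_{e=1}^n x_eA_e\Big). \tag{1}$$

Here all matrices are alternating (skew-symmetric with zero diagonal) over a field $\mathbb F$, and $A_1,\dots,A_n$ have rank at most two. Let $\operatorname{supp}P$ be the family of sets $S$ such that $\prod_{e\in S}x_e$ occurs in $P$.

### Previous results

Linear matroid parity is in P [L80]. It is in randomized NC through the isolation lemma [MVV, NSV]. The known derandomizations cover special cases and relaxations.

- Fenner, Gurjar and Thierauf [FGT] gave $n^{O(\log n)}$ isolating weight functions for bipartite matching. Gurjar and Thierauf [GT] extended this to linear matroid intersection.
- Svensson and Tarnawski [ST] gave $n^{O(\log^2 n)}$ weight functions for general matching. Their algorithm takes $O(\log^3 n)$ time on $n^{O(\log^2 n)}$ processors.
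- Gurjar, Oki and Raj [GOR] put *fractional* linear matroid parity in quasi-NC. They state the integral problem as open.
- Chatterjee, Ghosh, Gurjar, Raj and Thierauf [CGGRT] recently put bipartite matching and noncommutative rank in NC. For Lovász's matrix, noncommutative rank gives only the fractional optimum [OS].

To my knowledge, these are the best previous bounds.

### New results

For a prime $q$ and $0\le t<q$, put $h_t(e)=t^e\bmod q$. The weight of a set is the sum of the weights of its elements.

**Theorem 1 (isolation).** Let $\mu=11n^2$, let $k=\lceil\log_2(2\mu^2)\rceil$, and let $q>256\mu^9$ be prime. For every field, every nonzero $P$ of the form (1), and every $w\in\mathbb Z^n$, there are $t_1,\dots,t_k$ such that exactly one $S\in\operatorname{supp}P$ lexicographically minimizes
$$(w(S),h_{t_1}(S),\dots,h_{t_k}(S)).$$

We always take $q=n^{O(1)}$, so there are $n^{O(\log n)}$ tuples to try.

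**Corollary 2 (hitting sets).** Over any field with at least $nq$ elements, there is an explicit set of $n^{O(\log n)}$ points on which no nonzero polynomial (1) vanishes identically.

**Corollary 3 (parallel algorithms).** Work over $\mathbb Q$ or a fixed finite field, with weights given in unary. On inputs of length $\ell$, uniform circuits of size $\ell^{O(\log \ell)}$ and depth $O(\log^2\ell)$ can find each of the following, or report that none exists:

1. a maximum linear matroid parity set, and a minimum-weight parity base;
2. a minimum-weight feasible union of pairs in a linear delta-matroid, and a minimum-weight common feasible set of two linear delta-matroids;
3. a minimum-weight perfect matching in a general graph.

We do not prove membership in NC.

### Method

Koana and Wahlström [KW] represent a linear delta-matroid by a skew-symmetric matrix with extra, contracted coordinates. Solutions then extend to perfect matchings of the support graph. They observe that, in a suitable representation, the min–max theorem for parity [GIM] becomes a Tutte–Berge obstruction in that graph.

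We prove a weighted version of this principle: a representation that is extremal for given weights has no cancellation of its optimum (Sections 4 and 5). Such a representation may be huge, but it is used only in the analysis.

From its blossom structure we extract a *token graph* of polynomial size, whose cycles account for all ties between optimal solutions (Section 3). By extremality, refining the weights only splits vertices of the token graph. The girth-doubling argument of [FGT] then applies (Section 6).

## 2. Preliminaries

### Mixed matrices

A *mixed matrix* is $M=A+\sum_e x_eE_e$. Here $A$ is alternating over $\mathbb F$. The matrix $E_e$ has entry $1$ at an off-diagonal position $(e^+,e^-)$, entry $-1$ at $(e^-,e^+)$, and zeros elsewhere.

The *graph* of $M$ has a *constant edge* $uv$ whenever $A_{uv}\ne0$, and a *variable edge* $e^+e^-$ for each $e$. Parallel edges are allowed. The terms of $\operatorname{Pf}M$ correspond to the perfect matchings of this graph. Costs are given to variable edges, and constant edges always cost zero. The cost of a monomial is the total cost of its variables.

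We write $M[X]$ for a principal submatrix and $M-X$ for the result of deleting $X$. If $M[T]$ is nonsingular, the Schur complement $M/T$ satisfies

$$\operatorname{Pf}M[X\cup T]=\pm\operatorname{Pf}M[T]\cdot\operatorname{Pf}(M/T)[X]. \tag{2}$$

Thus $(M,T)$ is a contraction representation of $M/T$. For invertible $G$, eliminating the last two blocks gives

$$\begin{pmatrix}B&L&0\\-L^T&0&G\\0&-G^T&G^TXG\end{pmatrix}\ \longmapsto\ B+LXL^T. \tag{3}$$

### Facts from matching theory

A graph is *factor-critical* if deleting any one vertex leaves a graph with a perfect matching. We use two classical theorems [Sch, Chapters 24–26].

**Edmonds' duality.** For real edge weights $\omega$, there are numbers $y_v\ge0$ on vertices and $z_C\ge0$ on odd sets of size at least three, with the following properties. The support of $z$ is laminar, and $y_u+y_v+\sum_{C\supseteq\{u,v\}}z_C\ge\omega(uv)$ for every edge. A matching has maximum weight if and only if it uses only edges with equality, covers each $v$ with $y_v>0$, and has $(|C|-1)/2$ edges inside each $C$ with $z_C>0$.

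**Gallai–Edmonds.** Consider the subgraph induced by the vertices missed by some maximum matching. Its components are factor-critical. Every maximum matching has $(|K|-1)/2$ edges inside each such component $K$.

### Duals

Let $H$ be a multigraph on an odd vertex set $V$, with $|V|\ge3$ and integer edge costs $c$. Let $\mathcal L$ be a laminar family of odd sets of size at least three, with $V\in\mathcal L$. Its members are called *blossoms*.

The *children* of a blossom $C$ are its maximal proper subsets among the blossoms and singletons. Their number is $d_C$. The singleton children are the *own vertices* of $C$. For $C\ne V$, the parent of $C$ is $C^+$. We write $[e]$ for the smallest blossom containing the edge $e$, and $[e,f]$ for the smallest one containing both $e$ and $f$.

A *dual* is a triple $(p,\mathcal L,\theta)$, where $p:V\to\mathbb R$ and $\theta:\mathcal L\to\mathbb R$ is strictly increasing under inclusion, such that

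$$c(e)+p(u)+p(v)\ge\theta([e])\ \text{ for all }e=uv,\qquad \sum_{v\in V}p(v)=\sum_{C\in\mathcal L}\theta(C)\frac{d_C-1}{2}.$$

An edge is *tight* if its inequality is an equality. For a blossom or singleton $C$ and $v\in C$, a perfect matching of $C-v$ is *admissible* if it uses only tight edges and has $(|B|-1)/2$ edges inside every blossom $B\subseteq C$.

**Lemma 4.** Every perfect matching of $H-v$ costs at least $p(v)$, with equality exactly when it is admissible. An admissible matching of $C-v$ costs $p(v)$ plus a constant depending only on $C$.

*Proof.* Let $N$ be a perfect matching of $C-v$, with $n_B\le(|B|-1)/2$ edges inside each blossom $B$. Then

$$c(N)+\sum_{u\in C-v}p(u)\ \ge\ \sum_{e\in N}\theta([e])=\theta(C)|N|-\sum_{B\subsetneq C}\big(\theta(B^+)-\theta(B)\big)n_B\ \ge\ \sum_{B\subseteq C}\theta(B)\frac{d_B-1}{2}.$$

Equality holds throughout exactly when $N$ is admissible. ∎

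Now let $H$ be factor-critical. Define:

- $\pi(v)$, the minimum cost of a perfect matching of $H-v$;
- $\tau(e)=c(e)+\pi(u)+\pi(v)$ for $e=uv$;
- $\beta(e,f)$, the minimum, over connected subgraphs containing $e$ and $f$, of the largest $\tau$-value of an edge in the subgraph.

We will use the following observation.

(∗) *Every connected subgraph containing $e$ and $f$ has an edge $g$ with $[g]\supseteq[e,f]$.*

Indeed, the subgraph must join two children of the smallest blossom containing it.

The next lemma describes the known canonical dual of a factor-critical graph; compare [CGS].

**Lemma 5.** A factor-critical graph has a dual with $p=\pi$. For this dual, $C-v$ has an admissible matching for every blossom $C$ and every $v\in C$. Moreover,

$$\beta(e,f)=\max\{\tau(e),\tau(f),\theta([e,f])\}. \tag{4}$$

*Proof.* A perfect matching $N$ of $H-v$ has $\tau(N)=c(N)-\pi(v)+\sum_u\pi(u)$. Take $\omega=\Lambda-\tau$ with $\Lambda$ large. The maximum-weight matchings are then exactly the minimum-cost perfect matchings of the graphs $H-v$, over all $v$.

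Every vertex is missed by one of these matchings, so $y=0$ in Edmonds' duality. Let $\mathcal L$ be the support of $z$ together with $V$, and put $\theta(C)=\Lambda-\sum_{B\supseteq C}z_B$. The edge inequalities hold, and the optimal matchings are admissible. Applying the calculation in Lemma 4 to one of them gives the required value of $\sum p(v)$.

For $v\in C$, an optimal matching of $H-v$ restricts to an admissible matching of $C-v$. Thus the tight edges inside $C$ form a factor-critical, hence connected, graph. These edges have $\tau\le\theta(C)$, which proves "$\le$" in (4). Observation (∗) gives "$\ge$". ∎

## 3. The token graph

Let $H$ be the graph of a mixed matrix with variable edges $1,\dots,m$, and suppose $H$ is factor-critical. The definitions of $\pi,\tau,\beta$ also make sense for costs in $\mathbb Z^d$, ordered lexicographically.

The *signature* of the matrix is the list of the values $\pi(e^+)$, $\pi(e^-)$ and $\beta(e,f)$, over all variable edges $e,f$.

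For $1\le j\le\lfloor\log_2m\rfloor$, let $\lambda_e(j)$ be the $2^j$-th smallest of $\beta(e,1),\dots,\beta(e,m)$, counted with multiplicity. Write $\rho_b(\alpha)=b-\alpha$. For a possibly empty set $J=\{j_1>\dots>j_s\}$ of such indices, put

$$\sigma_{e,J}=\rho_{\lambda_e(j_1)}\circ\cdots\circ\rho_{\lambda_e(j_s)}.$$

The *token graph* has one arc for each variable edge $e$, each end $u$ of $e$, and each $J$:

$$\sigma_{e,J}(\pi(u))\ \longrightarrow\ \sigma_{e,J}(\pi(u)+c(e)),\qquad\text{with label }(-1)^{|J|}\mathbf 1_e\in\mathbb Z^m.$$

Its vertices are the values that occur as endpoints, so equal values are the same vertex. The token graph has at most $2m^2$ arcs and $4m^2$ vertices. It depends only on $c$ and the signature.

Walks may traverse arcs backwards, which negates the label. The label of a walk is the sum of the labels of its steps. On each arc, head minus tail equals $c\cdot\text{label}$. Hence

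$$c\cdot z=0\quad\text{for the label $z$ of every closed walk.} \tag{5}$$

**Lemma 6.** Suppose the costs are integers and every closed walk in the token graph has label zero. Then, for each $v$, all minimum-cost perfect matchings of $H-v$ use the same variable edges.

*Proof.* By hypothesis there is a map $\varphi:\mathbb R\to\mathbb Z^m$ such that $\varphi(\text{head})-\varphi(\text{tail})$ is the label of each arc. Put $\chi(e)=\mathbf 1_e$ for variable edges and $\chi(e)=0$ for constant edges. Fix the dual of Lemma 5.

*Frames.* We use a heavy–light decomposition, as in [SlT]. For a child $D$ of $C$, let $s(D)$ count the variable edges $f$ inside $D$ with $\tau(f)<\theta(C)$. Call one child maximizing $s(D)$ *heavy*, and the others *light*.

Assign to each blossom and singleton a set of affine maps, called its *frames*:

- the only frame of $V$ is the identity;
- every child of $C$ inherits each frame $\sigma$ of $C$;
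- a light child also receives $\sigma\circ\rho_{\theta(C)}$.

We first show that if $e$ is a tight variable edge, then every frame of $[e]$ is some $\sigma_{e,J}$. Let $B$ be a blossom with a light child $D\supseteq[e]$. By (4), exactly $s(D)\ge1$ variable edges $f$ have $\beta(e,f)<\theta(B)$. Counting also the edges of the heavy child, at least $2s(D)$ have $\beta(e,f)\le\theta(B)$.

The interval $(s(D),2s(D)]$ contains a power $2^j$, and so $\theta(B)=\lambda_e(j)$. Larger blossoms $B$ give larger $j$. This proves the assertion.

*The induction.* For a frame $\sigma$ of slope $\varepsilon=\pm1$, put $\psi_\sigma(v)=\varepsilon\varphi(\sigma(\pi(v)))$. We claim that for each blossom or singleton $C$, and each frame $\sigma$ of $C$, there is a vector $\gamma(C,\sigma)$ with

$$\chi(N)=\gamma(C,\sigma)+\psi_\sigma(v) \tag{6}$$

for all $v\in C$ and all admissible matchings $N$ of $C-v$. The case $C=V$ proves the lemma.

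The claim is trivial for singletons. Let $C$ be a blossom, and write $\rho=\rho_{\theta(C)}$. Let $G_C$ be the graph on the children of $C$ formed by the tight edges $e$ with $[e]=C$.

An admissible matching $N$ of $C-v$ consists of a matching $N'$ of $G_C$ that misses exactly one child, together with an admissible matching in each child. In particular, $G_C$ is factor-critical by Lemma 5. Applying (6) to the children gives

$$\chi(N)=\sum_D\gamma(D,\sigma)+\psi_\sigma(v)+\sum_{e\in N'}\delta(e),\qquad \delta(uu'):=\chi(uu')+\psi_\sigma(u)+\psi_\sigma(u').$$

It remains to show that $\sum_{e\in N'}\delta(e)$ is independent of $N$ and $v$.

Let $e=uu'$ be an edge of $G_C$ with $u'$ in a light child $D$. Tightness gives $\pi(u)+c(e)=\rho(\pi(u'))$. It follows that

$$\chi(e)=-\psi_{\sigma\rho}(u')-\psi_\sigma(u).$$

For a variable edge, this is the equation of an arc of the token graph. For a constant edge, both sides are zero.

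Apply (6) to one admissible matching of $D-u'$ in both frames $\sigma$ and $\sigma\rho$. We obtain

$$\delta(e)=\psi_\sigma(u')-\psi_{\sigma\rho}(u')=\gamma(D,\sigma\rho)-\gamma(D,\sigma).$$

Thus $\delta$ is constant on the edges of $G_C$ at any one light child.

Delete the heavy child from $G_C$, and let $K$ be a component of what remains. Then $\delta$ is constant on all edges of $G_C$ meeting $K$. Since $G_C$ is factor-critical, $|K|$ is even.

The matching $N'$ misses at most one vertex of $K$ and matches at most one to the heavy child. By parity it does both or neither. In either case exactly $|K|/2$ edges of $N'$ meet $K$. Each edge of $G_C$ meets exactly one such component, so the sum is constant. ∎

## 4. Making cancellation visible

Give each index $v$ a real *level* $y(v)$. Call a matrix $A$ *graded* if $A_{uv}\ne0$ implies $y(u)+y(v)=0$. Call a vector *homogeneous* if it is supported on one level.

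The next lemma is a graded form of the contraction min–max statement of [KW, Section 3.5], which rests on [GIM]; see also [GI]. We give a direct proof because we must preserve both the levels and the Schur complement.

**Lemma 7.** Let $M=A+Y$ be a singular mixed matrix on an even set $I$, with graded constant part $A$. There are new indices $T$, with levels, and a graded alternating matrix $\widehat A$ over $\mathbb F$ on $I\cup T$, such that:

- $\widehat A[T]$ is nonsingular and $\widehat A/T=A$;
- the graph of $\widehat A+Y$ has no perfect matching.

*Proof.* Add variable edges between pairs not yet joined by one, for as long as $M$ stays singular. It suffices to treat the resulting matrix.

Its kernel $\mathcal K$ over $\mathbb F(x)$ has dimension at least two. By maximality:

(†) *If a nonzero $\xi\in\mathcal K$ vanishes at two indices, they are joined by a variable edge.*

Let $Z$ be the set of indices at which all of $\mathcal K$ vanishes. By (†), each index in $Z$ is joined to every other index by a variable edge. Call the components of the graph of variable edges on $I\setminus Z$ *classes*, and let $s$ be their number.

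Let $U\subseteq\mathbb F^I$ be spanned by the coefficient vectors of all polynomial vectors in $\mathcal K$. This space has a homogeneous basis. To see this, give $x_e$ degree $y(e^+)+y(e^-)$. Since $A$ is graded, every polynomial kernel vector is a sum of kernel vectors whose $v$-th entry has degree $d-y(v)$, for some $d$ independent of $v$. Their coefficient vectors are homogeneous.

**Step 1: counting classes.** Let

$$\mathcal K'=\{\eta\in\mathbb F(x)^I:\eta^TM\alpha=0\text{ for all }\alpha\in U\}.$$

Then $\mathcal K'\supseteq\mathcal K$ and $\dim\mathcal K'=|I|-\dim U+\dim\mathcal K$.

For polynomial $\xi\in\mathcal K$, differentiating $M\xi=0$ gives $E_e\xi+M\partial_e\xi=0$. The coefficient vectors of $\partial_e\xi$ lie in $U$. Hence, for $\eta\in\mathcal K'$ and every variable edge $uv$,

$$\eta_u\xi_v=\eta_v\xi_u.$$

So $\mathcal K'$ vanishes on $Z$, and its restriction to each class $C$ is one-dimensional. Let $\kappa_C$ span this restriction, normalized to have a fixed coordinate equal to $1$. We conclude that

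$$s\ge|I|-\dim U+2. \tag{7}$$

**Step 2: $\kappa_C$ depends only on variables whose edges meet $C$.** Let $f$ be a variable edge not meeting $C$. Some $\xi\in\mathcal K$ vanishes at both ends of $f$ and has $\xi_C\ne0$. This is clear if both ends lie in $Z$. Otherwise $f$ meets exactly one class. Choose a nonzero kernel vector vanishing on that class; by (†) it does not vanish on $C$.

This $\xi$ remains a kernel vector when $x_f$ is replaced in $M$ by a new indeterminate. So that replacement does not change $\kappa_C$.

**Step 3: an alternating form on each class.** Define $b(\alpha,\alpha')=\alpha_C^T(A\alpha')_C$ on $U$. We show that $b$ is alternating.

Write $Y_C=Y[C]$. Kernel vectors satisfy $(A\xi)_C=-Y_C\xi_C$. For polynomial kernel vectors $\xi,\zeta$ and a new set of indeterminates $x'$, it follows that

$$b(\zeta(x'),\xi(x))+b(\xi(x),\zeta(x'))=\zeta_C(x')^T\big(Y_C(x')-Y_C(x)\big)\xi_C(x).$$

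The right side is a multiple of $\nu=\kappa_C(x')^T(Y_C(x')-Y_C(x))\kappa_C(x)$.

Let $x''$ agree with $x'$ on edges meeting $C$, and with $x$ elsewhere. Take a polynomial kernel vector $\xi$ with $\xi_C\ne0$. Then

$$0=\xi(x'')^T\big(M(x'')-M(x)\big)\xi(x).$$

By Step 2 and $\xi_Z=0$, this expression is $\nu$ times a nonzero factor. Thus $\nu=0$, and comparing coefficients shows that $b$ is skew-symmetric.

Also $b(\xi,\xi)=-\xi_C^TY_C\xi_C=0$ for every polynomial kernel vector $\xi$. The cross terms cancel, so $b(\alpha,\alpha)=0$ for each coefficient vector $\alpha$ of $\xi$. Hence $b$ is alternating, including in characteristic two.

Let $U_C$ be the projection of $U$ onto the coordinates in $C$, viewed as a subspace of $\mathbb F^I$. The form $b$ depends on its first argument only through this projection. By skew-symmetry the same holds for its second argument. So $b$ induces an alternating form $\Omega_C$ on $U_C$, with

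$$\Omega_C(\alpha,\alpha'_C)=\alpha^TA\alpha'\qquad(\alpha\in U_C,\ \alpha'\in U). \tag{8}$$

By (8), the radical of $\Omega_C+Y_C$ on $U_C\otimes\mathbb F(x)$ contains $\kappa_C$ and is contained in $\mathcal K'$. It is therefore one-dimensional. Consequently **$\dim U_C$ is odd**.

**Step 4: the construction.** Choose a homogeneous basis $\Theta_C$ of each $U_C$. Extend their union by a set $\Sigma$ of unit vectors to a basis $\Theta$ of $\mathbb F^I$. Let $G$ be the matrix with columns $\Theta$.

On $\bigoplus_CU_C$, consider the form $\Delta=A-\bigoplus_C\Omega_C$. By (8), its radical contains $U$. Write $\Delta$ as a matrix in the chosen basis, with zero rows and columns for $\Sigma$.

Choose $Q$ with $\Delta[Q]$ nonsingular and $|Q|=\operatorname{rank}\Delta$. Then $\Delta=\Delta[\cdot,Q]\Delta[Q]^{-1}\Delta[Q,\cdot]$. By (7),

$$|\Sigma|+|Q|\le|I|-\dim U\le s-2.$$

Let $I'$ and $Q'$ be copies of $I$ and $Q$. On the blocks $I,I',\Theta,Q'$, define

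$$\widehat A=\begin{pmatrix}0&\mathrm{Id}&0&0\\-\mathrm{Id}&0&G&0\\0&-G^T&G^TAG-\Delta&\Delta[\cdot,Q]\\0&0&\Delta[Q,\cdot]&-\Delta[Q]\end{pmatrix}.$$

Eliminating $Q'$ and then applying (3) gives $A$.

Give $v'\in I'$ level $-y(v)$. Give each basis vector, and its copy in $Q'$ if it has one, the level of its support. Each $\Omega_C$ is graded by (8), because homogeneous vectors of $U_C$ lift to homogeneous vectors of $U$. Hence $\widehat A$ is graded.

Finally, delete $Z\cup\Sigma\cup Q'$ from the graph of $\widehat A+Y$. The matrix $G^TAG-\Delta$ has no entries between different sets $\Theta_C$. Thus no remaining edge leaves any of the $s$ odd sets $C\cup C'\cup\Theta_C$, where $C'\subseteq I'$ is the copy of $C$. The copies of the vertices of $Z$ are isolated.

We have deleted at most $|Z|+s-2$ vertices and left at least $|Z|+s$ odd components. So there is no perfect matching. ∎

## 5. Extremal representations

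### Preparing the matrix

Fix a nonzero $P$ as in (1). Write $A_e=a_eb_e^T-b_ea_e^T$. Then $\sum x_eA_e=LXL^T$, where $L$ has columns $a_e,b_e$ and $X$ consists of $n$ disjoint variable edges. By (3) with $G=\mathrm{Id}$, there is a mixed matrix with disjoint variable edges whose Pfaffian is $\pm P$.

Among the vertices not incident with variable edges, eliminate a maximal nonsingular principal submatrix. The remaining such vertices are pairwise nonadjacent, so there are at most $2n$ of them. The matrix now has order at most $4n$.

Add a new vertex $r$. Then add an *auxiliary* variable edge between every pair of vertices, numbering these edges after the original ones. Call the result $M^*$. It has $m\le n+\binom{4n+1}{2}\le\mu$ variables, and it has two properties:

- The monomials of $\operatorname{Pf}(M^*-r)$ without auxiliary variables are exactly those of $P$.
- For every $v$, the polynomial $\operatorname{Pf}(M^*-v)$ is nonzero and involves exactly the variables whose edges avoid $v$.

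### Models

A *model* is a mixed matrix $M$ of odd order, in the same $m$ variables, such that for every $e$ and both signs, $\operatorname{Pf}(M-e^\pm)$ is a nonzero scalar multiple of $\operatorname{Pf}(M^*-e^\pm)$. Ends that coincide in $M^*$ need not coincide in $M$.

Fix one end of a variable edge located at $r$ in $M^*$. In any model, $r$ denotes the position of this end.

A model is *critical* if its graph is factor-critical. For example, $M^*$ is critical.

**Lemma 8.** Every model $M$ has a principal submatrix $M[K]$ that is a critical model. For $v\in K$, the minimum cost of a perfect matching after deleting $v$ is the same in both graphs.

*Proof.* Every end of a variable edge is missed by a maximum matching. So each variable edge lies in a Gallai–Edmonds component.

For such a component $K$ and $v\in K$, the perfect matchings after deleting $v$ are exactly the unions of a perfect matching of $K-v$ and one of the complement of $K$. Therefore

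$$\operatorname{Pf}(M-v)=\pm\operatorname{Pf}(M[K]-v)\operatorname{Pf}(M-K).$$

If $e$ lies in $K$, the ratio $\operatorname{Pf}(M-e^+)/\operatorname{Pf}(M-e^-)$ thus involves only variables in $K$. But this ratio depends on every variable whose edge shares exactly one end with $e$ in $M^*$.

Since $M^*$ has variable edges between all pairs, all variable edges lie in one component $K$. Then $\operatorname{Pf}(M-K)$ is a nonzero scalar, and all edges outside $K$ cost zero. ∎

Fix costs $c$, and order signatures coordinatewise. A critical model is *$c$-maximal* if no critical model has a strictly larger signature.

Every signature entry has the form $c\cdot z$ with $z\in\{0,1,2,3\}^m$. So there are finitely many signatures, and each is dominated by that of a $c$-maximal model.

The next lemma is in the spirit of Murota's combinatorial relaxation [M]. For matroids, Iwata and Kobayashi [IK] also certify optimal weights using auxiliary coordinates.

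**Lemma 9.** Let $c$ be integer costs and let $M$ be a $c$-maximal model. Then $\pi(r)$ is the minimum cost of a monomial of $\operatorname{Pf}(M-r)$.

*Proof.* Every monomial costs at least $\pi(r)$. Suppose that none costs exactly $\pi(r)$. Start from the dual of Lemma 5. We extend the model and the dual until no admissible matching misses $r$.

For a blossom $C$ and $v\in C$, let $\Phi(C,v)$ be the sum of the terms of $\operatorname{Pf}M[C-v]$ that come from admissible matchings. By Lemma 4, our supposition says that $\Phi(V,r)=0$.

**Step 1: creating ports.** Process the blossoms $C\ne V$, children before parents. We will ensure that the only edges leaving a processed blossom are special edges, called its *ports*, which end at own vertices of its parent. So when $C$ is processed, all edges leaving $C$ start in its set $O$ of own vertices.

Add four copies $O_1,\dots,O_4$ of $O$. Make $O_1,O_2$ own vertices of $C$, and $O_3,O_4$ own vertices of $C^+$. For each edge leaving $C$, move its end $v\in O$ to $v_4$.

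Let $g$ be an invertible $O\times O$ matrix over $\mathbb F$, chosen below, with $g_{vi}=0$ unless $p(v)=p(i)$. Insert the following blocks, together with their negative transposes:

$$M[O,O_1]=g,\quad M[O_1,O_2]=M[O_2,O_3]=\mathrm{Id},\quad M[O_3,O_4]=g^T.$$

The ports of $C$ are the edges $i_2i_3$ for $i\in O$. Call $i_2$ the *inner end* and $i_3$ the *outer end*.

*The result is a model.* In a chain of blocks $B_1,B_2,B_3$, eliminating the two middle layers leaves $B_1B_2^{-T}B_3$. So eliminating all four copies restores the old matrix, and (2) handles the old vertices.

The signed Pfaffians $\pm\operatorname{Pf}(M-v)$ of the new matrix form a kernel vector $\xi$. The rows $O_1$ and $O_3$ give $g^T\xi_O=\xi_{O_2}=g^T\xi_{O_4}$. Hence $\xi_{v_4}=\xi_v$, which handles the moved ends.

*The dual extends.* Put

$$p(i_1)=\theta(C)-p(i),\quad p(i_2)=p(i_4)=p(i),\quad p(i_3)=\theta(C^+)-p(i).$$

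All new edges are tight, and the equation for $\sum p$ is preserved. For every old edge $e$, the blossom $[e]$ and the values of $p$ at its ends are unchanged.

*Choice of $g$.* The *amplitude* of port $i$ is $\Phi_i=\Phi(C,i_2)$. In a matching counted by $\Phi_i$, every other $j_2$ is matched to $j_1$. Expanding along $i_1$ gives

$$\Phi_i=\pm\sum_{v\in O}g_{vi}\,\varepsilon_v\,\Phi_{\rm old}(C,v),$$

where the sign $\varepsilon_v$ depends only on $v$.

By Lemma 4, polynomials $\Phi_{\rm old}(C,v)$ with different values $p(v)$ share no monomials. Gaussian elimination within each value of $p$ therefore gives a $g$ for which the nonzero amplitudes are linearly independent over $\mathbb F$.

Call a port *live* if its amplitude is nonzero, and *dead* otherwise. Processing later blossoms does not change these amplitudes.

**Step 2: localizing the cancellation.** Every edge is now a port or joins two own vertices of one blossom. Let $M_C$ be the mixed matrix formed by the tight edges between own vertices of $C$. For an own vertex $v$,

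$$\Phi(C,v)=\sum_{\mathbf i}\pm\operatorname{Pf}\big(M_C-v-\operatorname{out}(\mathbf i)\big)\prod_D\Phi_{i_D}. \tag{9}$$

Here $\mathbf i$ selects one port $i_D$ of each child blossom $D$, and $\operatorname{out}(\mathbf i)$ is the set of their outer ends.

If $v$ instead lies in a child blossom $B$, then $\Phi(C,v)$ is $\Phi(B,v)$ times a sum of the same form. In that sum no port of $B$ is selected, and there is no $v$ to delete from $M_C$.

The matrix $M_C$ and the different children use disjoint sets of variables. So the products of live amplitudes are linearly independent over the field generated by the variables of $M_C$. If such a sum vanishes, each Pfaffian in it whose selected ports are all live must vanish.

Step 1 preserved $p(r)$ and, up to a scalar, $\operatorname{Pf}(M-r)$. Thus $\Phi(V,r)=0$ still holds. Let $C^*$ be the smallest blossom containing $r$ with $\Phi(C^*,r)=0$.

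For $C=C^*$, and for every blossom $C$ not containing $r$, form $M_C^+$ from $M_C$ as follows.

- For each child blossom not containing $r$, add a helper vertex. Join it by new variable edges to the outer ends of that child's live ports.
- If $r\notin C$, add one more helper. Join it by new variable edges to the inner ends of the dead ports of $C$.
- If $r$ is an own vertex of $C$, delete it.

The order of $M_C^+$ is $d_C\pm1$, which is even. Expanding along the helpers and using the preceding conclusion about (9) gives $\operatorname{Pf}M_C^+=0$.

**Step 3: removing the cancellation.** The constant part of $M_C^+$ is graded by the levels $y(v)=p(v)-\theta(C)/2$, with arbitrary levels on helpers. Apply Lemma 7 to get $\widehat A$ and $T$.

In the model, replace the constant part of $M_C$ by $\widehat A$ with the helper rows and columns removed. Keep all other edges. Eliminating $T$ restores the previous matrix, so we still have a model.

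Make the indices in $T$ own vertices of $C$, with $p=y+\theta(C)/2$. All new edges are tight. Since $\widehat A[T]$ is nonsingular and graded, $T$ splits into pairs of opposite levels. So the equation for $\sum p$ is preserved, and we still have a dual.

Do this for all the matrices $M_C^+$, and call the resulting graph $H'$. Suppose $H'-r$ has an admissible matching $N$. It uses exactly one port of each blossom not containing $r$, and no port of any other blossom.

If $N$ uses a dead port, let $C$ be a minimal blossom whose used port is dead. Otherwise let $C=C^*$. Take the edges of $N$ between own vertices of $C$, and match each helper to the end of the corresponding used port. This gives a perfect matching excluded by Lemma 7.

Hence $H'-r$ has no admissible matching.

**Step 4: the signature increases.** Pass to a critical model by Lemma 8, and denote its functions by $\pi',\tau',\beta'$. Lemma 4 gives $\pi'\ge p$ and $\pi'(r)>p(r)$. At the ends of variable edges, $p$ still equals the original $\pi$.

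Thus $\tau'(e)\ge\tau(e)$ for variable edges, and $\tau'(e)\ge\theta([e])$ for all edges. By (∗) and (4),

$$\beta'(e,f)\ge\max\{\tau(e),\tau(f),\theta([e,f])\}=\beta(e,f)$$

for all variable edges $e,f$. The signature has strictly increased, contradicting maximality. ∎

## 6. Proof of Theorem 1

Give each original variable the cost $c^0(e)=(0,w(e))$, and each auxiliary variable the cost $(1,0)$. We choose $t_1,\dots,t_k$ in turn and put

$$c^i=(c^0,h_{t_1},\dots,h_{t_i}),$$

ordered lexicographically. We also choose $c^i$-maximal models $M_i$, with token graphs $\Gamma_i$. Start with any $c^0$-maximal model $M_0$.

**Consecutive token graphs are compatible.** Given any $t_{i+1}$, choose a $c^{i+1}$-maximal model $M_{i+1}$ whose $c^{i+1}$-signature dominates that of $M_i$.

Dropping the last coordinate is additive and weakly preserves lexicographic order. It therefore commutes with minima, maxima and order statistics. In particular, the $c^i$-signature of $M_{i+1}$ dominates that of $M_i$. By maximality of $M_i$, these two signatures are equal.

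So dropping the last coordinate maps each arc of $\Gamma_{i+1}$ to the corresponding arc of $\Gamma_i$. Every closed walk of $\Gamma_{i+1}$ maps to a closed walk of $\Gamma_i$ with the same length and label.

**Doubling.** We arrange that, for $i\ge1$, every closed walk of length at most $2^i$ in $\Gamma_i$ has label zero.

Let $\mathcal Z_i$ be the set of nonzero labels of closed walks of length at most $2^{i+1}$ in $\Gamma_i$. We claim that $|\mathcal Z_i|\le256\mu^8$. For $i=0$ there are at most $(2m+1)^2$ such labels.

For $i\ge1$, cut such a walk into four walks of length at most $2^{i-1}$. By induction, two walks of length at most $2^{i-1}$ with the same start and end have the same label. So the four cut points determine the label, and $|\mathcal Z_i|\le(4\mu^2)^4$.

For $i<k$, the entries of each $z\in\mathcal Z_i$ have absolute value at most $2^k<q$. Hence $\sum_ez_et^e$ is a nonzero polynomial modulo $q$, with at most $\mu$ roots. Since $q>256\mu^9$, we can choose $t_{i+1}$ so that

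$$h_{t_{i+1}}\cdot z\ne0\qquad\text{for all }z\in\mathcal Z_i.$$

Now take a closed walk of length at most $2^{i+1}$ in $\Gamma_{i+1}$, with label $z$. Compatibility gives $z\in\mathcal Z_i\cup\{0\}$. Equation (5) gives $h_{t_{i+1}}\cdot z=0$. Thus $z=0$, completing the induction.

**Conclusion.** The graph $\Gamma_k$ has at most $2\mu^2\le2^k$ arcs. So all its cycles, and hence all its closed walks, have label zero.

To apply the integer-cost lemmas, map $(\alpha_1,\dots,\alpha_{k+2})$ to $\sum_j\alpha_jR^{k+2-j}$ for a large integer $R$. Across all critical models, only finitely many values occur as matching costs, $\tau$-values or token vertices. Choose $R$ to preserve their strict order. Then $M_k$ remains maximal, and its labelled token graph is unchanged up to isomorphism.

By Lemma 9, every minimum-cost monomial of $\operatorname{Pf}(M_k-r)$ comes from a minimum-cost perfect matching of the graph of $M_k-r$. By Lemma 6, all these matchings use the same variable edges. So $\operatorname{Pf}(M^*-r)$ has a unique minimum-cost monomial.

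The first cost coordinate counts auxiliary variables, and $P\ne0$. This monomial is therefore the unique lexicographic minimum in $\operatorname{supp}P$. ∎

## 7. Proofs of the corollaries

**Proof of Corollary 2.** For each tuple $(t_1,\dots,t_k)$, substitute

$$x_e=\prod_{i=1}^kz_i^{h_{t_i}(e)}.$$

By Theorem 1 with $w=0$, some tuple leaves $P$ nonzero. Each $z_i$ has degree less than $nq$. So it suffices to let each $z_i$ range over $nq$ field elements. This gives $q^k(nq)^k=n^{O(\log n)}$ points. ∎

**Proof of Corollary 3.** We first find a minimum-weight member of $\operatorname{supp}P$, following [MVV]. For all tuples in parallel, substitute

$$x_e=z_0^{w(e)}\prod_{i=1}^k z_i^{h_{t_i}(e)}$$

into the matrix in (1). Multiply the matrix by a power of $z_0$ to clear negative exponents. Its determinant has $O(\log\ell)$ variables, each of degree $\ell^{O(1)}$.

Evaluate the determinant on a grid of $\ell^{O(\log\ell)}$ points. Over a finite field, use an extension of polynomial size. Each evaluation is in NC² [BCP]. Then interpolate one variable at a time. Each of the $O(\log\ell)$ stages applies a precomputed linear map of polynomial dimension, in depth $O(\log\ell)$. Over $\mathbb Q$, clear denominators first; all integers have polynomially many bits.

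Do the same with $x_e=0$, for every $e$. The *candidate* of a tuple is the set of those $e$ for which setting $x_e=0$ removes the lexicographically least monomial of the determinant. The determinant is the square of the Pfaffian, so the candidate of an isolating tuple is the isolated set.

Each candidate $S$ can be checked with one determinant. In the mixed matrix with disjoint variable edges from Section 5, delete the ends of the edges in $S$ and test whether the constant part is nonsingular. Compare all valid candidates pairwise and return the first one of least weight. If there is none, then $P=0$. The total size is $\ell^{O(\log\ell)}$ and the depth is $O(\log^2\ell)$.

It remains to express the three problems in the form (1).

1. For parity bases, use Lovász's matrix. For maximum cardinality, pad the dimension to be even and add all pairs of distinct unit vectors. Give these pairs weight one and the original pairs weight zero. Every independent union of original pairs extends to a parity base. So a minimum-weight parity base contains a maximum parity set.

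2. Take a contraction representation $(A,T)$, in which $F$ is feasible exactly when $A[F\cup T]$ is nonsingular. The usual twist representation converts to this form by relabelling coordinates and adding an identity block [KW]. Add one variable edge for each pair. Then $S\in\operatorname{supp}P$ exactly when the pairs outside $S$ form a feasible set, so we negate the weights. For intersection, take the direct sum and pair the two copies of each element.

3. For perfect matching, use the Tutte matrix. ∎
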